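\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\YM}{\mathcal{YM}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\X}{\mathcal X}
\newcommand{\CP}{\mathbf{CP}}

\title{Non-self-dual Yang-Mills connections for every metric\\ on blown-up four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an existence theorem for irreducible Yang-Mills connections which are neither self-dual nor anti-self-dual, with no assumption on the metric. If $X$ is any closed oriented $4$-manifold and $k$ is large enough in terms of the topology of $X$, then every Riemannian metric on $X\#k\overline{\CP}{}^2$ carries at least $2^{k-4}$ such connections. They have holonomy $\SO(3)$ and Morse index zero. More generally, exponentially many exist as soon as $b_2$ is large in terms of the fundamental group and of $\min(b^+,b^-)$.
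\end{abstract}

\section{Introduction}

The solutions of the Yang-Mills equation used in four-dimensional topology \cite{DK} are instantons, that is, self-dual or anti-self-dual connections. By a theorem of Taubes \cite{T1}, irreducible instantons exist on every closed oriented Riemannian $4$-manifold. Much less is known about the other irreducible solutions. On the round sphere, $\mathrm{SU}(2)$ examples were found by Sibner, Sibner and Uhlenbeck \cite{SSU} and by Sadun and Segert \cite{SS}. Further examples are due to Parker \cite{Parker} and Wang \cite{Wang}. All these constructions use isometries of the base.

For a general metric one has to turn to the calculus of variations. Taubes \cite{T2,T3} set up a Morse theory for the Yang-Mills energy. With min-max constructions in view, Gauvrit and Laurain \cite{GL} proved that the Morse index is lower semi-continuous, and the index plus nullity upper semi-continuous, under bubble tree convergence. With Rivi\`ere, they extended this to the Sacks-Uhlenbeck relaxation \cite{GLR}. Such results describe the limit of a variational scheme, but that limit may consist only of instantons and abelian connections. Gluing instantons of opposite signs also meets obstructions, see Waldron and Yin \cite{WY}. The purpose of this paper is to produce, on a large class of manifolds and for \emph{all} metrics, solutions which are neither instantons nor reducible.

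Let $(M^4,h)$ be a closed, connected, oriented Riemannian manifold and $P$ an $\SO(3)$-bundle over $M$. We give $\mathfrak{so}(3)\simeq\mathfrak{su}(2)$ the norm $|\xi|^2=-\mathrm{tr}_{\mathbf C^2}\,\xi^2$. For a connection $A$ on $P$ we set
\[
E^\pm(A)=\frac1{8\pi^2}\int_M|F_A^\pm|^2\,\mathrm{vol}_h,\qquad \YM(A)=4\pi^2\big(E^+(A)+E^-(A)\big).
\]
The \emph{charge} $\kappa=-p_1(P)/4$ satisfies
\begin{equation}\label{CW}
E^-(A)-E^+(A)=\kappa .
\end{equation}
By \cite{DW}, the bundles with a given class $w_2=w\in H^2(M;\Z_2)$ are classified by their charge, which ranges over a coset of $\Z$ in $\frac14\Z$. We denote them by $P(w,\kappa)$. If $w$ is the reduction of an integral class $L$, the coset is $-L\cdot L/4+\Z$. Our starting point is the weak compactness of minimizing sequences.

\begin{theorem}[Sedlacek \cite{Sed}]\label{sedlacek}
Let $(A_k)$ be a minimizing sequence for $\YM$ on $P(w,\kappa)$. There is a smooth Yang-Mills connection $A$ on some bundle $P(w,\kappa')$ such that, up to a subsequence and away from finitely many points, $A_k$ converges to $A$ weakly in $\mathrm W^{1,2}$ in suitable local gauges.
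\end{theorem}

The closest earlier work is that of Yin \cite{Yin}. For $\SO(3)$-bundles and an arbitrary metric, he used test connections to show that a minimizing sequence either converges strongly or gives rise to an instanton. This leaves the nature of the minimizers open. For special metrics, irreducible instantons may exist even when the expected dimension of their moduli space is negative. Moreover, an indefinite intersection form provides infinitely many abelian competitors. Our main result is that these two families cannot account for all minimizers.

\begin{theorem}\label{main}
For every finitely presented group $\Gamma$ and every integer $m\geq0$ there is $N=N(\Gamma,m)$ with the following property. Let $M$ be a closed, connected, oriented $4$-manifold with
\[
\pi_1(M)\simeq\Gamma,\qquad \min\big(b^+(M),b^-(M)\big)\leq m,\qquad b_2(M)\geq N .
\]
Then, for every Riemannian metric on $M$, there are at least $2^{\,b_2(M)-m-4}$ pairwise non-isomorphic $\SO(3)$-bundles on which
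\begin{enumerate}
\item the infimum of $\YM$ is attained by a smooth connection,
\item every minimizer has holonomy $\SO(3)$ and is neither self-dual nor anti-self-dual.
\end{enumerate}
\end{theorem}

Blowing up changes neither $\pi_1$ nor $b^+$, so we obtain the following.

\begin{corollary}
For every closed, connected, oriented $4$-manifold $X$ there is $k_0$ such that, for $k\geq k_0$, every Riemannian metric on $X\#k\overline{\CP}{}^2$ carries at least $2^{k-4}$ inequivalent Yang-Mills connections with holonomy $\SO(3)$ and Morse index zero which are neither self-dual nor anti-self-dual.
\end{corollary}

Bourguignon and Lawson \cite{BL} proved that on a compact oriented homogeneous $4$-manifold, a weakly stable Yang-Mills connection with Lie algebra $\mathfrak{su}(2)$ is an instanton or is abelian; see Stern \cite{Stern} for minimizers with other groups. The examples of $\CP^2$ and $S^2\times S^2$ therefore show that some lower bound on $b_2$ is necessary. On the manifolds of theorem \ref{main}, the conclusion of Bourguignon and Lawson fails for every metric.

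The theorem does not settle the existence problem on all $4$-manifolds. The constant $N$ is effective but very large, and we do not treat general manifolds with $b^+$ and $b^-$ of comparable size. Nor do we construct solutions of positive index.

The proof goes as follows. Assume $b^-\leq m$, fix a class $w$ with integer charges and no flat connection, and let $K$ be the first charge which carries an anti-self-dual connection. In section \ref{sec2} we show that the infimum of $E^+$ is attained for the charges $0,\dots,K-1$, that it decreases strictly at each step, and that its last value is at most $1$. This part follows Taubes and Yin. If all these minimizers were reducible, their curvatures would give a sequence of $K$ lattice points with consecutive squares. The new ingredient is a pair of estimates on $K$, both independent of the metric. In section \ref{sec3} we prove that such a sequence has length at most exponential in $b_2$, provided its initial energy is controlled. In section \ref{sec4} we use a counting lemma from the appendix to show that only $2^{o(b_2)}$ classes $w$ contain a reducible Yang-Mills connection with $E^+\leq1$ and exponentially bounded charge.

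\section{Self-dual energy: monotonicity and existence of minimizers}\label{sec2}

We fix $w$ and define
\[
e_w(\kappa)=\inf\{E^+(A)\mid A\text{ is a connection on }P(w,\kappa)\}.
\]
By \eqref{CW}, the infimum of $E^-$ is $\bar e_w(\kappa)=e_w(\kappa)+\kappa$, and $E^+$, $E^-$ and $\YM$ have the same minimizing sequences.

The strict inequality below goes back to Taubes \cite{T2}, and is the analogue of an estimate of Brezis and Coron for harmonic maps \cite{BC}. Versions of it appear in \cite{IM,Yin,MR}. We include a proof of the form we need.

\begin{proposition}\label{gluing}
Let $A$ be a smooth connection on $P(w,\kappa)$. Then $e_w(\kappa+1)\leq E^+(A)$, with strict inequality if $F_A^+\not\equiv0$. Likewise $\bar e_w(\kappa-1)\leq E^-(A)$, with strict inequality if $F_A^-\not\equiv0$. In particular $\bar e_w$ is non-decreasing and
\begin{equation}\label{lip}
e_w(\kappa+1)\leq e_w(\kappa)\leq e_w(\kappa+1)+1 .
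\end{equation}
\end{proposition}

\begin{proof}
The second statement is the first one for the opposite orientation, and the last follows by taking infima. We prove the first.

Choose $p\in M$, with $F_A^+(p)\neq0$ if possible. Take oriented normal coordinates at $p$, with radius $r$, and a radial gauge. Then $h$ is Euclidean up to $O(r^2)$ and the connection form $a$ of $A$ satisfies $|a|\leq Cr$. Let $\omega_1,\omega_2,\omega_3$ be the standard constant self-dual forms. In singular gauge, the anti-self-dual instanton on $\R^4$ of charge one and size $\lambda$ is
\[
\beta=\frac{\lambda^2}{r(r^2+\lambda^2)}\sum_{i=1}^3\iota_{\partial_r}\omega_i\otimes T_i ,\qquad |F_\beta|\leq \frac{C\lambda^2}{(r^2+\lambda^2)^2}.
\]
Here $(T_i)$ is a suitable basis of $\mathfrak{so}(3)$, which may be replaced by its image under any rotation. There is a gauge $g$, homogeneous of degree zero, in which $\beta$ extends smoothly to the origin.

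Let $\chi(r)$ be a non-increasing cut-off function, equal to $1$ for $r\leq\rho$ and to $0$ for $r\geq2\rho$, and put $A'=A+\chi\beta$. Since $g^{-1}ag$ is Lipschitz, $A'$ is a Lipschitz connection on $P(w,\kappa+1)$. It is a $\mathrm W^{1,2}$-limit of smooth connections, so $e_w(\kappa+1)\leq E^+(A')$. We have
\[
F_{A'}=F_A+\dd\chi\wedge\beta+G,\qquad G=\chi F_\beta+(\chi^2-\chi)\beta\wedge\beta+\chi(a\wedge\beta+\beta\wedge a).
\]
As $F_\beta$ is anti-self-dual for the Euclidean metric, $|F_\beta^+|\leq Cr^2|F_\beta|$. Hence, with $C$ independent of $\rho$ and $\lambda$,
\[
|G^+|\leq\frac{C\lambda^2}{r^2+\lambda^2}+O_\rho(\lambda^4),\qquad
\dd\chi\wedge\beta=\frac{\lambda^2\chi'(r)}{r^3}\sum_i\dd r\wedge\iota_{\partial_r}\omega_i\otimes T_i+O_\rho(\lambda^4).
\]
It follows that $\int|G^+|\leq C\lambda^2\rho^2+O_\rho(\lambda^4)$ and $\int|F_{A'}^+-F_A^+|^2=O_\rho(\lambda^4|\log\lambda|)$. For Euclidean self-dual forms $\eta,\omega$ one has $\langle\eta,\dd r\wedge\iota_{\partial_r}\omega\rangle=\frac12\langle\eta,\omega\rangle$. Using $\int\chi'\,\dd r=-1$ and $|S^3|=2\pi^2$, we obtain
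\[
8\pi^2\big(E^+(A')-E^+(A)\big)\leq\lambda^2(-2\pi^2\Theta+C\rho)+O_\rho(\lambda^4|\log\lambda|),
\]
where $\Theta=\sum_i\langle F_A^+(p),\omega_i\otimes T_i\rangle$. Letting $\lambda\to0$ gives the weak inequality.

Suppose $F_A^+(p)\neq0$. As a function of the rotation applied to $(T_i)$, $\Theta$ has mean zero. It is not identically zero, because rotations span the space of $3\times3$ matrices. We can thus arrange $\Theta>0$. Choosing first $\rho$ and then $\lambda$ small gives $E^+(A')<E^+(A)$.
\end{proof}

The next statement is a form of Yin's alternative \cite{Yin}. Flat connections count as anti-self-dual.

\begin{proposition}\label{attained}
Let $\kappa\geq0$, and assume that no bundle $P(w,\kappa')$ with $\kappa'\leq\kappa$ carries an anti-self-dual connection. Then $\YM$ has a smooth minimizer on $P(w,\kappa)$, no minimizer is an instanton, and $e_w(\kappa+1)<e_w(\kappa)$.
\end{proposition}

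\begin{proof}
Let $A$ and $\kappa'$ be given by theorem \ref{sedlacek}. In the local gauges the curvatures converge weakly in $\mathrm L^2$. Lower semi-continuity, applied separately to their two components, gives
\[
E^+(A)\leq e_w(\kappa),\qquad E^-(A)\leq\bar e_w(\kappa).
\]
If $\kappa'<\kappa$, then $F_A^+\not\equiv0$ by assumption, and proposition \ref{gluing} gives the contradiction $e_w(\kappa)\leq e_w(\kappa'+1)<E^+(A)$. If $\kappa'>\kappa$, then $F_A^-\not\equiv0$ by \eqref{CW}, and we get the contradiction $\bar e_w(\kappa)\leq\bar e_w(\kappa'-1)<E^-(A)$. So $\kappa'=\kappa$ and $A$ is a minimizer.

No connection on $P(w,\kappa)$ is anti-self-dual. None is self-dual either, since by \eqref{CW} it would be flat. Finally, proposition \ref{gluing} gives $e_w(\kappa+1)<E^+(A)=e_w(\kappa)$.
\end{proof}

\section{Contribution of the reducible connections}\label{sec3}

\subsection{Reducible connections as lattice points}

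\begin{definition}
An \emph{integral lattice of type $(n,m)$} is a lattice $\Lambda$ of full rank in a Euclidean space of dimension $n\geq1$ with an orthogonal splitting $W=W^+\oplus W^-$, such that $\dim W^-\leq m$ and the form
\[
x\cdot y=\langle x^+,y^+\rangle-\langle x^-,y^-\rangle
\]
is integer valued on $\Lambda$. We write $\kappa(x)=-x\cdot x$.
\end{definition}

We will often use two facts. First, $|x\cdot y|\leq|x||y|$, so the vectors of $\Lambda$ of length less than $1$ span a totally isotropic subspace. Second, a subspace on which the form is negative semi-definite injects into $W^-$, and so has dimension at most $m$.

A class $\ell\in H^1(M;\Z_2)$ defines local systems $\Z_\ell$ and $\R_\ell$. Every $L\in H^2(M;\Z_\ell)$ is the twisted Euler class of a Euclidean plane bundle $V$ with $w_1(V)=\ell$. The $\SO(3)$-bundle $V\oplus\det V$ has $w_2\equiv L+\ell^2 \pmod 2$ and $p_1=L\cdot L$. We identify $H^2(M;\R_\ell)$ with the space of twisted harmonic forms, equipped with the $\mathrm L^2$ norm and the splitting into self-dual and anti-self-dual forms. The bundle $V$ has Yang-Mills connections, namely those whose curvature is the harmonic representative of $2\pi L$. They satisfy $E^\pm=|L^\pm|^2/4$.

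Let $\Lambda_\ell$ be the image of the map $L\mapsto[L]$ from $H^2(M;\Z_\ell)$ to $H^2(M;\R_\ell)$. The orthogonal sum $\Lambda_M=\bigoplus_\ell\Lambda_\ell$ is an integral lattice. We set
\[
\X_w=\Big\{\tfrac12[L]\ \Big|\ \ell\in H^1(M;\Z_2),\ L\in H^2(M;\Z_\ell),\ L+\ell^2\equiv w \bmod 2\Big\}\subset\tfrac12\Lambda_M .
\]
When $M$ is simply connected, $\X_w$ is just a coset of $H^2(M;\Z)$.

\begin{proposition}\label{dictionary}
Assume that $w$ is not the class $w_2$ of a flat $\SO(3)$-bundle.
\begin{enumerate}
\item Every $x\in\X_w$ satisfies $|x^+|^2\geq e_w(\kappa(x))$.
\item If $x,x'\in\X_w$ and $x'-x\in2\Lambda_M$, then $(x+x')/2\in\X_w$.
\item If $P(w,\kappa)$ has a minimizer whose holonomy is not $\SO(3)$, then there is $x\in\X_w$ with $\kappa(x)=\kappa$ and $|x^+|^2=e_w(\kappa)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each $x\in\X_w$ comes from a connection on $P(w,\kappa(x))$ with $E^\pm=|x^\pm|^2$. This proves the first point, and shows that $0\notin\X_w$.

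The part of $\X_w$ indexed by $\ell$ is invariant under translation by $\Lambda_\ell$. This proves the second point when $x$ and $x'$ have the same index. If their indices were different, we would have $x\in2\Lambda_\ell$, and hence $0\in\X_w$.

For the third point, the minimizer is not flat, so its restricted holonomy group is $\SO(2)$. Its holonomy group lies in the normalizer $\mathrm O(2)$. It is therefore one of the Yang-Mills connections on $V\oplus\det V$ described above.
\end{proof}

\subsection{Runs of reducible minimizers are short}

Propositions \ref{attained} and \ref{dictionary} lead to the following notion, which no longer involves connections.

\begin{definition}\label{run}
Let $\Lambda$ be an integral lattice. A \emph{run of length $K$} consists of a set $\X\subset\frac12\Lambda$ on which $\kappa$ is integer valued, a non-increasing function $e:\Z\to[0,+\infty[$, and points $x_0,\dots,x_{K-1}\in\X$, such that
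\begin{enumerate}
\item $|x^+|^2\geq e(\kappa(x))$ for all $x\in\X$,
\item $(x+x')/2\in\X$ whenever $x,x'\in\X$ and $x'-x\in2\Lambda$,
\item $\kappa(x_j)=j$ and $|x_j^+|^2=e(j)>e(j+1)$ for $0\leq j<K$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{short}
For every $m$ there is $C(m)$ such that the length of any run in an integral lattice of type $(n,m)$ satisfies
\[
K\leq\big(2^n(1+e(0))\big)^{C(m)} .
\]
\end{theorem}

Let $C_m$ and $\gamma_m$ be the constants of lemma \ref{sparse}. Given a run, we let $J$ be the smallest integer such that
\begin{equation}\label{J}
J\geq\max\big\{17,\ e(0),\ 2((m+1)!)^2\big\},\qquad J^{\gamma_m}>C_m4^n .
\end{equation}
It is bounded by a power of $2^n(1+e(0))$ with exponent depending only on $m$. The main step is to show that a long run produces a very short lattice vector at every scale.

\begin{lemma}\label{null}
Let $R$ be an integer with $R>J^{2m+2}$ and $2RJ\leq K$. There are $\xi\in\frac12\Lambda$ and $z\in\Lambda$ such that
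\[
|\xi|^2\leq4RJ,\qquad|z|^2\leq J^{2m+2}/R,\qquad \xi\cdot z\neq0 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: an interval on which $e$ is almost constant.} Since $0\leq e\leq J$ on the non-negative integers, there is $s\in\{0,\dots,R-1\}$ with
\[
e(2sJ)-e(2sJ+2J)\leq J/R .
\]
The group $\frac12\Lambda/2\Lambda$ has $4^n$ elements. So there is a set $S\subset\{2sJ,\dots,2sJ+J-1\}$ with $|S|\geq J/4^n$ such that
\[
y_{ij}=\tfrac12(x_j-x_i)\in\Lambda\quad\text{for all }i,j\in S .
\]
For $i\in S$ we have $|x_i|^2=i+2e(i)\leq4RJ$.

Let $i<j$ be in $S$ and $y=y_{ij}$. The midpoint $c=(x_i+x_j)/2$ lies in $\X$, and the parallelogram law gives
\[
\kappa(c)=\frac{i+j}2-\kappa(y),\qquad e(\kappa(c))\leq|c^+|^2=\frac{e(i)+e(j)}2-|y^+|^2 .
\]
Since $e(j)<e(i)$, we get $e(\kappa(c))<e(i)$. Thus $\kappa(c)>i$, that is, $\kappa(y)<(j-i)/2$. This is where the strict monotonicity is used.

We also have $-\kappa(y)\leq|y^+|^2\leq e(0)\leq J$, so $\kappa(c)\leq2sJ+2J$. Therefore
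\[
|y^+|^2\leq e(i)-e(\kappa(c))\leq J/R<1 .
\]
As $\kappa(y)$ is an integer and $\kappa(y)\geq-|y^+|^2$, it is non-negative. Using $|y|^2=\kappa(y)+2|y^+|^2$, we conclude that for all $i,j\in S$,
\begin{equation}\label{holder}
0\leq\kappa(y_{ij})\leq\tfrac12|i-j|,\qquad|y_{ij}^+|^2\leq J/R,\qquad|y_{ij}|^2\leq J .
\end{equation}

\emph{Step 2: construction of short vectors.} Among the $y_{ij}$, choose a maximal family $y_1,\dots,y_r$, possibly empty, whose Gram matrix $(y_k\cdot y_l)$ is negative definite. Then $r\leq m$. Let $U$ be its span, $\Delta\geq1$ the absolute value of its Gram determinant, and $\Pi$ the projection onto $U$ which is orthogonal for the form $x\cdot y$. Put
\[
z_{ij}=\Delta\,(y_{ij}-\Pi y_{ij}).
\]
By Cramer's rule and \eqref{holder}, $z_{ij}$ is a combination of $y_{ij},y_1,\dots,y_r$ with integer coefficients of absolute value at most $m!\,J^m$. Thus $z_{ij}\in\Lambda$ and
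\[
2|z_{ij}^+|^2\leq2((m+1)!)^2J^{2m+1}/R\leq J^{2m+2}/R<1 .
\]
So the integer $z_{ij}\cdot z_{ij}$ is not positive. It is not negative either, since $y_{ij}$ could then be added to the family. Hence $|z_{ij}|^2=2|z_{ij}^+|^2\leq J^{2m+2}/R$.

It remains to show that $x_k\cdot z_{ij}\neq0$ for some $i,j,k\in S$. We can then take $\xi=x_k$ and $z=z_{ij}$.

\emph{Step 3: one of the products does not vanish.} Assume the contrary. The span $Z$ of the $z_{ij}$ is totally isotropic, since $|z_{ij}|<1$. For the form $x\cdot y$, it is orthogonal to $U$ and to all the $x_k$ with $k\in S$. The vectors $x_i-\Pi x_i$, $i\in S$, are thus orthogonal to $Z$ and differ from one another by elements of $Z$. Consequently $\kappa(x_i-\Pi x_i)$ does not depend on $i$.

Equip $U$ with the Euclidean norm $\|u\|^2=\kappa(u)$ and put $u_i=\Pi x_i$. We have just seen that $\|u_i\|^2-i$ is constant on $S$. Moreover $u_j-u_i=2\Pi y_{ij}$ and $\Pi y_{ij}\cdot\Pi y_{ik}=y_{ij}\cdot y_{ik}$. So the differences of the $u_i$ have integer scalar products, and $\|u_i-u_j\|^2\leq2|i-j|$ by \eqref{holder}. Lemma \ref{sparse} now gives
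\[
J/4^n\leq|S|\leq C_mJ^{1-\gamma_m},
\]
which contradicts \eqref{J}.
\end{proof}

\begin{proof}[Proof of theorem \ref{short}]
Put $R_i=J^{(2m+4)(i+1)}$ for $0\leq i\leq m$. It suffices to prove that $K<2JR_m$. Otherwise, lemma \ref{null} provides a pair $(\xi_i,z_i)$ for each $R_i$. For $i<j$,
\[
|\xi_i|^2|z_j|^2\leq4J^{2m+3}R_i/R_j\leq4/J<1/4 .
\]
Since $\xi_i\cdot z_j\in\frac12\Z$, this product vanishes. The matrix $(\xi_i\cdot z_j)$ is thus triangular with non-zero diagonal, and $z_0,\dots,z_m$ are linearly independent. But they have length less than $1$, so they span a totally isotropic subspace, whose dimension is at most $m$. This is a contradiction.
\end{proof}

\subsection{The need for a bound on the initial energy}

The dependence on $e(0)$ in theorem \ref{short} cannot be removed. Take $\Lambda=\Z^2$ with $|(p,q)^\pm|^2=\frac12(tp\pm q/t)^2$, where $t^2=2K$. The coset $\X=(\frac12,0)+\Lambda$ and the points $x_j=(\frac12,-j)$ form a run of length $K$. Here $e(j)=(K-j)^2/(4K)$ for $0\leq j\leq K$, and $e$ is extended by constants. This is the lattice of $S^2\times S^2$ when the two factors have very different areas.

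Since the metric is arbitrary, we must therefore select classes $w$ for which $e_w(0)$ is controlled. Poincar\'e duality provides many of them.

\begin{proposition}\label{many}
Assume $b^-(M)\leq m<b=b_2(M)$. For every metric, there are at least $2^{b-m-3}$ classes $w\in H^2(M;\Z_2)$ whose charges are integers and which satisfy $e_w(0)\leq b^4$.
\end{proposition}

\begin{proof}
Consider the untwisted lattice $\Lambda_0$, of rank $b$, and its Euclidean successive minima $\lambda_1\leq\dots\leq\lambda_b$. Its vectors of length less than $1$ span at most $m$ dimensions, so $\lambda_{m+1}\geq1$. The intersection form is unimodular, so the Euclidean dual of $\Lambda_0$ is $\star\Lambda_0$, which is isometric to $\Lambda_0$. Banaszczyk's transference theorem \cite{Ban} states that $\lambda_i(\Lambda)\lambda_{b+1-i}(\Lambda^*)\leq b$ for every Euclidean lattice $\Lambda$ of rank $b$. Hence $\lambda_{b-m}\leq b$.

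Choose independent vectors $v_1,\dots,v_{b-m}\in\Lambda_0$ of length at most $b$, and let $\Lambda'$ be the intersection of $\Lambda_0$ with their span. It is a direct summand of $\Lambda_0$. After lifting it to $H^2(M;\Z)$, we obtain an injection of $\Lambda'/2\Lambda'$ into $H^2(M;\Z_2)$. Subtracting even multiples of the $v_i$, we see that each class in $\Lambda'/2\Lambda'$ has a representative $L$ with $|L|\leq b^2$.

The classes with $L\cdot L$ even form a subspace of codimension at most one. On this subspace, $1+L\cdot L/2$ is a non-zero polynomial function of degree at most two over $\Z_2$, so it is non-zero on at least a quarter of the points. Thus at least $2^{b-m-3}$ classes satisfy $L\cdot L\equiv0\pmod 4$, and their charges are integers.

For such a class $w$, put $x=L/2$. If $\kappa(x)\leq0$, then $e_w(0)\leq e_w(\kappa(x))\leq|x^+|^2$. Otherwise $e_w(0)=\bar e_w(0)\leq\bar e_w(\kappa(x))\leq|x^-|^2$. In both cases $e_w(0)\leq b^4$.
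\end{proof}

\section{Existence of irreducible minimizers}\label{sec4}

We now compare theorem \ref{short} with the counting estimate of lemma \ref{count}.

\begin{proof}[Proof of theorem \ref{main}]
Orient $M$ so that $b^-\leq m$, write $b=b_2(M)$, and fix a metric. In this proof, $C$ denotes constants depending only on $\Gamma$ and $m$.

\emph{The size of $\Lambda_M$.} The number $d=\dim H^1(M;\Z_2)$ depends only on $\Gamma$. Computing the Euler characteristic over $\R$ and over $\Z_2$ gives $\dim H^2(M;\Z_2)\leq b+2d$. By the Bockstein sequence of $0\to\Z_\ell\to\Z_\ell\to\Z_2\to0$, the group $H^2(M;\Z_\ell)$ has rank at most $b+2d$, and its torsion subgroup $T_\ell$ satisfies $|T_\ell/2T_\ell|\leq2^d$. The signature is multiplicative under double covers, so $H^2(M;\R_\ell)$ has the same signature as $M$. Its negative part therefore has dimension at most $m+d$. Hence $\Lambda_M$ is of type $(n,m')$ with
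\[
b\leq n\leq2^d(b+2d),\qquad m'=2^d(m+d).
\]

\emph{The choice of classes.} The class $w_2$ of a flat bundle is pulled back from the finite group $H^2(\Gamma;\Z_2)$. Let $\mathcal W$ be the set of classes given by proposition \ref{many}, with those of flat bundles removed. Then $|\mathcal W|\geq2^{b-m-3}-C$.

For $w\in\mathcal W$, let $K(w)$ be the smallest charge $\kappa$ such that $P(w,\kappa)$ carries an anti-self-dual connection, with $K(w)=+\infty$ if there is none. By \eqref{CW} and the absence of flat connections, $K(w)\geq1$. Proposition \ref{attained} shows that for $0\leq j<K(w)$ the bundle $P(w,j)$ has minimizers, that none is an instanton, and that $e_w(j+1)<e_w(j)$.

Call $w$ \emph{exceptional} if each of these bundles has a minimizer whose holonomy is not $\SO(3)$. If $w$ is not exceptional, one of these bundles satisfies both conclusions of the theorem.

\emph{Exceptional classes are rare.} Let $w$ be exceptional. By proposition \ref{dictionary}, $\X_w$ and $e_w$ give a run of length $K$ for every finite $K\leq K(w)$. Since $e_w(0)\leq b^4$, theorem \ref{short} shows that
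\[
K(w)\leq\big(2^n(1+b^4)\big)^{C(m')}\leq2^{Cb} .
\]
By \eqref{lip}, $e_w(K(w)-1)\leq1$. So the last point $x=\frac12[L]$ of the run of length $K(w)$ satisfies $|x^+|^2\leq1$ and $|x^-|^2\leq K(w)$. This gives
\[
|L^+|\leq2,\qquad|L^-|\leq2^{Cb} .
\]
By lemma \ref{count}, there are at most $\exp(Cb/\log b)$ possibilities for the class of $[L]$ in $\Lambda_M/2\Lambda_M$. This class determines $w\equiv L+\ell^2$ up to the choice of $\ell$ and of an element of $T_\ell/2T_\ell$, that is, up to at most $4^d$ choices.

The number of non-exceptional classes in $\mathcal W$ is therefore at least
\[
2^{b-m-3}-C-4^d\exp(Cb/\log b).
\]
This exceeds $2^{b-m-4}$ once $b\geq N(\Gamma,m)$. Distinct classes $w$ give non-isomorphic bundles, which completes the proof.
\end{proof}

For some intersection forms, a congruence replaces section \ref{sec3}, and a solution follows directly from proposition \ref{attained}. We record this observation because it gives small examples.

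\begin{proposition}
Let $M$ be simply connected. Assume that its signature is $4$ modulo $8$, or that its intersection form is definite of rank at least $4$. Then every metric on $M$ carries a Yang-Mills minimizer with holonomy $\SO(3)$ which is not an instanton.
\end{proposition}

\begin{proof}
It suffices to find $w\neq0$ with integer charges and with no integral lift of square zero. Indeed, proposition \ref{attained} then applies to $P(w,0)$, and proposition \ref{dictionary} shows that the minimizer has holonomy $\SO(3)$.

In the first case take $w=w_2(M)$. The square of each of its lifts is congruent to the signature modulo $8$, see \cite{MH}. In the second case, the count in the proof of proposition \ref{many} gives at least $2^{b_2-3}\geq2$ classes with integer charges, and any non-zero one will do.
\end{proof}

\appendix
\section{Annexes}

\subsection{Points with distinct integer squared norms}

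The following lemma was used in step 3 of lemma \ref{null}. The induction on the dimension, based on the integrality of a Gram determinant, is modeled on the classical clustering argument for lattice points on spheres, as used for instance in \cite{Bou}.

\begin{lemma}\label{sparse}
For $r\geq0$ put $\gamma_r=2/(r+2)!$. There is $C_r\geq1$ with the following property. Let $S$ be a subset of an interval of $J$ consecutive integers. Let $(u_i)_{i\in S}$ be points of a Euclidean space whose affine span has dimension at most $r$. Assume that
\begin{enumerate}
\item $\|u_i\|^2-i$ does not depend on $i\in S$,
\item $\|u_i-u_j\|^2\leq2|i-j|$ for all $i,j\in S$,
\item $\langle u_j-u_i,u_k-u_i\rangle\in\Z$ for all $i,j,k\in S$.
\end{enumerate}
Then $|S|\leq C_rJ^{1-\gamma_r}$.
\end{lemma}

\begin{proof}
If $r=0$, the first condition gives $|S|\leq1$. Let $r\geq1$. By induction we may assume that the affine span has dimension exactly $r$. Moving the origin to its orthogonal projection on this span changes all the $\|u_i\|^2$ by the same constant. So we may assume that the ambient space is $\R^r$.

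Let $H=\lceil J^{1/(r+2)}\rceil$, and cut the interval into at most $2J/H$ blocks of at most $H$ consecutive integers. Call a block \emph{full} if the corresponding points affinely span $\R^r$. By induction, the other blocks contain in total at most
\[
\frac{2J}H\,C_{r-1}H^{1-\gamma_{r-1}}\leq2C_{r-1}J^{1-\gamma_r}
\]
elements of $S$.

Let $i\in S$ lie in a full block. There are $j_1,\dots,j_r\in S$ in this block such that the vectors $v_k=u_{j_k}-u_i$ form a basis. Their Gram matrix is integral and positive definite, with trace at most $2rH$. Its determinant is at least $1$, so its smallest eigenvalue is at least $(2rH)^{1-r}$. The identity
\[
2\langle u_i,v_k\rangle=j_k-i-\|v_k\|^2
\]
gives $|\langle u_i,v_k\rangle|\leq2H$. It follows that $\|u_i\|^2\leq4rH^2(2rH)^{r-1}$. By the first condition, at most $1+4rH^2(2rH)^{r-1}$ indices $i$ satisfy this bound. This number is $O_r(J^{1-1/(r+2)})$, and $1/(r+2)\geq\gamma_r$.
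\end{proof}

\subsection{Counting vectors with bounded self-dual part}

The next estimate is in the spirit of the reverse Minkowski theorem of Regev and Stephens-Davidowitz for positive definite integral lattices \cite{RS}. We need a version for indefinite forms, in which the negative part may be exponentially long.

\begin{lemma}\label{count}
For every $m$ there is $C(m)$ such that, for every integral lattice $\Lambda$ of type $(n,m)$ with $n\geq2$ and every $\rho\geq2$, the vectors $L\in\Lambda$ with $|L^+|\leq2$ and $|L^-|\leq\rho$ represent at most
\[
\exp\Big(C(m)\,\frac{n+\log\rho}{\log n}\Big)
\]
classes of $\Lambda/2\Lambda$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ contain one such vector from each class represented, and let $V$ be its real span. Choose the integer $t\geq1$ with $\sqrt n\leq2^t<2\sqrt n$. The $|\mathcal A|^t$ sums
\[
s=L_0+2L_1+\dots+2^{t-1}L_{t-1},\qquad L_i\in\mathcal A,
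\]
are pairwise distinct modulo $2^t\Lambda$, since successive reductions modulo $2$ recover $L_0,L_1,\dots,L_{t-1}$. They satisfy $|s^+|\leq4\sqrt n$ and $|s^-|\leq2\rho\sqrt n$.

Choose $v_1,\dots,v_n\in\mathcal A$ spanning $V$, with repetitions allowed, and set $\Phi(s)=(s\cdot v_i)_i\in\Z^n$. The kernel of $\Phi$ on $\Lambda\cap V$ is totally isotropic, so it has rank at most $m$. Each fiber of $\Phi$ therefore contains at most $2^{tm}$ of our sums.

It remains to count the images. Write $\Phi(s)=\Phi_+s^+-\Phi_-s^-$, where $\Phi_\pm:W^\pm\to\R^n$ is given by $\Phi_\pm u=(\langle u,v_i^\pm\rangle)_i$. The unit cubes centered at the distinct images have disjoint interiors. They lie in the image of the ball of radius $\sqrt3$ of $W^+\oplus W^-\oplus\R^n$ under the linear map
\[
(u,u',u'')\longmapsto\sqrt n\,\big(4\Phi_+u+2\rho\,\Phi_-u'+u''\big).
\]
The unit ball of $\R^n$ has volume at most $(2\pi\mathrm e/n)^{n/2}$. Hence the number of images is at most
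\[
(6\pi\mathrm e)^{n/2}\det(I+B_++B_-)^{1/2},\qquad B_+=16\,\Phi_+\Phi_+^*,\quad B_-=4\rho^2\,\Phi_-\Phi_-^* .
\]
Both matrices $B_\pm$ are positive semi-definite. The trace of $B_+$ is at most $64n$, while $B_-$ has rank at most $m$ and norm at most $4n\rho^4$. By the inequality of arithmetic and geometric means,
\[
\det(I+B_++B_-)\leq\det(I+B_+)\det(I+B_-)\leq65^n(1+4n\rho^4)^m .
\]
We conclude that
\[
|\mathcal A|^t\leq2^{tm}(390\pi\mathrm e)^{n/2}(1+4n\rho^4)^{m/2}.
\]
Taking logarithms and using $t\geq\frac12\log_2n$ proves the lemma.
\end{proof}

\end{document}
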